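\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cT}{\mathcal T}
\newcommand{\one}{\mathbf 1}

\title{On Herz's convolutor problem for Kunze--Stein groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that on any second countable Kunze--Stein group, for all but countably many $p$, every $L^p$-convolutor is a pseudomeasure and Kaplansky's density theorem holds. For real semisimple algebraic groups of arbitrary rank, we confine the possible exceptions to an explicit finite set of rational numbers.
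\end{abstract}

\section{Introduction}

In the early 1970s, C.~Herz \cite{Herz} studied two $L^p$-analogues of the von Neumann algebra of a locally compact group $G$. Let $1<p<\infty$ and let $\lambda(f)$ denote left convolution by $f$. The algebra $CV_p(G)$ of \emph{convolutors} consists of the bounded operators on $L^p(G)$ that commute with right translations. The algebra $PM_p(G)$ of \emph{pseudomeasures} is the weak$^*$ closure of $\lambda(C_c(G))$. The two agree for $p=2$, and Herz showed that they agree for every $p$ when $G$ is amenable. This left the following question.

\begin{problem}[see \cite{DS} and {\cite[\S1]{Gardella}}]\label{prob}
For which $G$ and $p$ is $CV_p(G)=PM_p(G)$?
\end{problem}

Building on work of Cowling \cite{Cow98}, Daws--Spronk \cite{DS} proved the equality for groups with the Haagerup--Kraus approximation property. Vergara \cite{Vergara} extended it to groups with the $p$-approximation property. However, a connected simple Lie group with finite center and real rank at least two has neither property, for any $p$ \cite{LdlS,HdL,Vergara}. We know of no published answer to Problem~\ref{prob} for such a group and any $p\ne2$.

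\begin{center}
\emph{We answer Problem~\ref{prob} for semisimple groups of every rank,\\ outside a countable set of exponents which is finite in the real case.}
\end{center}

A unimodular group is a \emph{Kunze--Stein (KS) group} if convolution maps $L^q(G)\times L^2(G)$ boundedly into $L^2(G)$ whenever $1\le q<2$. Examples are:
\begin{enumerate}[label=(\roman*),nosep]
\item connected semisimple Lie groups with finite center (Cowling \cite{Cow78});
\item simply connected simple algebraic groups over non-Archimedean local fields (Veca \cite{Veca});
\item closed boundary-transitive groups of tree automorphisms (Nebbia \cite{Nebbia}).
\end{enumerate}
We prove a stronger property than the one in Problem~\ref{prob}.

\begin{definition}
A group $G$ has \emph{property $(K_p)$} if every $T\in CV_p(G)$ is a strong limit of operators $\lambda(f_j)$ with $f_j\in C_c(G)$ and $\|\lambda(f_j)\|_{p\to p}\le\|T\|_{p\to p}$.
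\end{definition}

\begin{theorem}\label{thm:KS}
A second countable Kunze--Stein group has $(K_p)$ for all but countably many $p\in(1,\infty)$.
\end{theorem}

Our main result locates the possible exceptions for real groups.

\begin{theorem}\label{thm:main}
Let $G$ be the group of real points of a connected semisimple algebraic group, and let $\mathsf h$ be the largest Coxeter number of a simple factor of $\mathfrak g_{\mathbb C}$. Then $G$ has $(K_p)$ for every $p\in(1,\infty)$ such that
\begin{equation}\label{eq:generic}
2m/p\notin\Z\qquad\text{for all integers }1\le m<2\mathsf h .
\end{equation}
\end{theorem}

For $G$ and $p$ as in either theorem, $CV_p(G)$ is therefore the dual of the Fig\`a-Talamanca--Herz algebra $A_p(G)$. We single out the following case.

\begin{corollary}
Let $G=\mathrm{SL}(n,\R)$ or $\mathrm{SL}(n,\mathbb C)$. Then $CV_p(G)=PM_p(G)$ for all but finitely many $p$, including every irrational $p$ and every $p$ with $|2/p-1|<1/(2n)$.
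\end{corollary}

We do not decide the finitely many rational $p\neq2$ excluded by \eqref{eq:generic}. Nor do we know whether the exceptional set in Theorem~\ref{thm:KS} can be nonempty.

The method shares its $K$-finite reduction with Liang's work \cite{Liang} on Cowling's integrability conjecture. There, a matrix coefficient is made $K$-finite by the Hecke algebra, its leading exponents give room to lower $p$, and the Samei--Wiersma theorem \cite{SW} turns this room into a uniform statement. An individual convolutor has no such room (Proposition~\ref{prop:counter}). For Theorem~\ref{thm:KS} we create it by letting $p$ vary. For Theorem~\ref{thm:main} we keep $p$ fixed and use $(1^\circ)$ smoothing by the Hecke algebra, $(2^\circ)$ the leading term of the kernel along each face of the Weyl chamber, and $(3^\circ)$ transference:
\begin{align*}
T\in CV_p(G)&\overset{(1^\circ)}{\implies}\text{$T$ is approximated by $K$-finite kernels $f\in L^p(G)$}\\
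&\overset{(2^\circ)}{\implies}\text{the profiles of $f$ on boxes of side $R$ have multiplier norm $O(R^{1/2})$}\\
&\overset{(3^\circ)}{\implies}\text{cutting $f$ off at distance $R$ increases its norm by $o(1)$.}
\end{align*}
Step $(2^\circ)$ inverts the intertwining operators of standard modules. Condition \eqref{eq:generic} keeps us away from their reducibility points.

\subsection*{Borrowed ideas}
Smoothing a convolutor into an $L^p$ function is due to Cowling \cite{Cow98}; see also \cite{DS}. The interpolation in Section~\ref{sec:KS} is close to that of \cite{SW}, and the pigeonhole argument there resembles Struwe's monotonicity trick. The transference in step $(3^\circ)$ follows Ionescu \cite{Ionescu}. For radial kernels on trees, Celotto--Meda--Wr\'obel \cite{CMW} characterized convolutors by Euclidean multipliers, and step $(2^\circ)$ is a relative of their result. That intertwining operators govern leading terms goes back to Harish-Chandra and Langlands.

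\section{Approximation of convolutors}\label{sec:approx}

All groups are second countable and unimodular. Let $\cB_p$ be the weak operator closure of
\[
\{\lambda(f): f\in C_c(G),\ \|\lambda(f)\|_{p\to p}\le1\}.
\]
This set is bounded and convex, so $\cB_p$ is also its strong closure and its weak$^*$ closure. Thus $(K_p)$ says that $\cB_p$ is the unit ball of $CV_p(G)$, and it implies $CV_p(G)=PM_p(G)$.

Transposition shows that $(K_p)$ and $(K_{p'})$ are equivalent, where $1/p+1/p'=1$. Property $(K_2)$ is Kaplansky's density theorem. Condition \eqref{eq:generic} is also symmetric in $p$ and $p'$. \emph{From now on, $1<p<2$.}

If $T\in CV_p(G)$ and $\phi\in C_c(G)$, then $T\phi\in L^p(G)$. Since $T$ commutes with right convolutions,
\begin{equation}\label{eq:smooth}
T\lambda(\phi)=\lambda(T\phi).
\end{equation}

We recall the usual extension of the KS inequality.

\begin{lemma}\label{lem:KS}
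Let $G$ be a KS group. For $1\le q<p\le2$ there is a constant $C_{q,p}$ with $\|\lambda(f)\|_{p\to p}\le C_{q,p}\|f\|_q$. The constants $C_{q,2}$ can be taken bounded on compact subsets of $[1,2)$.
\end{lemma}

\begin{proof}
For the first claim, interpolate the KS inequality with $L^1*L^1\subset L^1$. For the second, interpolate it with $L^1*L^2\subset L^2$.
\end{proof}

\section{Kunze--Stein groups}\label{sec:KS}

Fix a countable subset of $C_c(G)$ that is dense in every $L^q(G)$, $1\le q<\infty$. A \emph{test functional} is a finite sum $\Psi(T)=\sum_i\int_G(Tv_i)w_i$ with $v_i,w_i$ in this subset. There are countably many of them, and each makes sense for every exponent. Put
\[
a_\Psi(p)=\sup_{T\in\cB_p}|\Psi(T)|,\qquad
b_\Psi(p)=\sup\{|\Psi(T)|:T\in CV_p(G),\ \|T\|_{p\to p}\le1\}.
\]
Both are bounded functions of $p$, and $a_\Psi\le b_\Psi$. By Hahn--Banach, $(K_p)$ holds iff $a_\Psi(p)=b_\Psi(p)$ for every $\Psi$.

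\begin{lemma}\label{lem:open}
Let $G$ be a KS group, $\Psi$ a test functional, $X\subset(1,2)$ a compact interval and $\varepsilon>0$. There is $\kappa>0$ such that $b_\Psi(q)\le a_\Psi(p)+\varepsilon$ whenever $q,p\in X$ and $0<p-q<\kappa$.
\end{lemma}

\begin{proof}
Choose a probability density $\phi\in C_c(G)$ with $\sum_i\|\phi*v_i-v_i\|_q\|w_i\|_{q'}<\varepsilon/2$ for all $q\in X$. Let $T$ be in the unit ball of $CV_q(G)$ and put $f=T\phi$. By \eqref{eq:smooth},
\[
|\Psi(T)-\Psi(\lambda(f))|\le\varepsilon/2,\qquad \|\lambda(f)\|_{q\to q}\le1,\qquad\|f\|_q\le\|\phi\|_q .
\]
Lemma~\ref{lem:KS} gives $\|\lambda(f)\|_{2\to2}\le C$, where $C\ge1$ is independent of $q\in X$ and of $T$. By Riesz--Thorin, $\|\lambda(f)\|_{p\to p}\le C^\vartheta$, where $1/p=(1-\vartheta)/q+\vartheta/2$.

Now approximate $f$ in $L^q$ by functions $f_j\in C_c(G)$. As $q<p$, Lemma~\ref{lem:KS} shows that $\lambda(f_j)\to\lambda(f)$ in operator norm on $L^p$. Hence $\lambda(f)\in C^\vartheta\cB_p$, and so $b_\Psi(q)\le C^\vartheta a_\Psi(p)+\varepsilon/2$. Finally, $\vartheta\to0$ uniformly as $p-q\to0$.
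\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:KS}]
Fix $\Psi$, $X$ and $\varepsilon$. We claim that $b_\Psi(p)>a_\Psi(p)+2\varepsilon$ for only finitely many $p\in X$. Otherwise, since $a_\Psi$ is bounded, two such points $q<p$ satisfy $p-q<\kappa$ and $|a_\Psi(p)-a_\Psi(q)|<\varepsilon$. Lemma~\ref{lem:open} then gives $b_\Psi(q)\le a_\Psi(q)+2\varepsilon$, a contradiction. Taking the union over all $\Psi$ and countably many $X$ and $\varepsilon$, we see that $(K_p)$ fails for at most countably many $p\in(1,2)$.
\end{proof}

\section{Real semisimple groups}\label{sec:ss}

In this section and the next, $G$ is as in Theorem~\ref{thm:main}. \emph{Constants inside exponentials depend only on $G$ and $p$.} Other constants may also depend on the functions under consideration.

\subsection{Lengths}
Fix an Iwasawa decomposition $G=KAN_0$, with set of simple roots $S$ and rank $r=|S|$. We identify $A$ with $\R^S$ through the coordinates $\alpha(\log a)$, but write it multiplicatively. Put $\Lambda=\Z^S$, $D=[0,1)^S$ and $\delta(a)=e^{2\rho(\log a)}$, and let $A^+$ be the closed positive chamber.

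For $I\subset S$, let $\Lambda_I$ consist of the points of $\Lambda$ whose coordinates vanish outside $I$. Let $Q_I=M_IN_I$ be the standard parabolic subgroup whose Levi factor is the centralizer of $\Lambda_I$, and let $\bar N_I$ be the opposite unipotent radical. Define
\[
\ell(kal)=\log\delta(a)\quad(a\in A^+),\qquad \beta(kan)=\bar\beta(\bar nak)=\log\delta(a)\quad(a\in A),
\]
for $k,l\in K$, $n\in N_0$ and $\bar n\in\bar N_0$. Realize $G$ as a matrix group with $A$ diagonal, and write $|u|=\|u-1\|$. We use the following standard facts, for which we refer to \cite{Knapp,Wallach}.

\begin{enumerate}[label=(G\arabic*)]
\item\label{G1} The function $\ell$ is subadditive and invariant under inversion. One has $\log\|g\|\le C(1+\ell(g))$, and $\ell(u)\le C|u|$ near the identity. The factors of $g$ in $KM_IN_I$, $M_IN_IK$ or $\bar N_IM_IK$ have length at most $C(1+\ell(g))$. For compact $\Omega$, the volume of $\Omega\cap g\Omega g^{-1}$ is $O(e^{-\ell(g)})$.
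\item\label{G2} One has $\bar\beta\le\ell$. On $N_0$, one has $\bar\beta\ge0$ and $\ell\le C(1+\bar\beta)$. For $\sigma>1/2$, the Gindikin--Karpelevich integral $\int_{N_I}e^{-\sigma\bar\beta(n)}\,dn$ converges.
\item\label{G3} If the $I$-coordinates of $a\in A^+$ are at least $L$, then $|a^{-1}na|\le Ce^{C\ell(n)-L}$ for $n\in N_I$, and $|a\bar na^{-1}|\le Ce^{C\ell(\bar n)-L}$ for $\bar n\in\bar N_I$.
\end{enumerate}

For $Q=MN=Q_I$, put $\ell_Q(g)=\max_{k\in K\cap M}\bar\beta(kg)$. This function is left $\bar N$-invariant and right $K$-invariant. On $M$ it equals $\log\delta_Q+\ell_M$, where $\delta_Q=|\det\mathrm{Ad}|_{\mathfrak n}|$ and $\ell_M$ is defined like $\ell$ using the positive roots of $M$. Since $\Lambda_I$ centralizes $M$, \ref{G2} gives
\begin{equation}\label{eq:lQ}
\ell(ag)\ge\log\delta(a)+\ell_Q(g)\qquad(a\in\Lambda_I,\ g\in G).
\end{equation}

\subsection{The Hecke algebra and $K$-finite kernels}
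Let $\cH$ be the convolution algebra of left and right $K$-finite functions in $C_c^\infty(G)$. Let $\cF_0$ be the set of $f\in L^p(G)$ for which $\lambda(f)$ is bounded on $L^p(G)$, and put
\[
\cF_{j+1}=\{\phi*f*\psi:\phi,\psi\in\cH,\ f\in\cF_j\}.
\]
These sets decrease with $j$, and $\cH*\cF_j\subset\cF_j$.

\begin{lemma}\label{lem:pointwise}
Let $f\in\cF_1$. For $g\in G$ and $u,v$ near the identity,
\[
|f(g)|\le Ce^{-\ell(g)/p},\qquad|f(ugv)-f(g)|\le C(|u|+|v|)e^{-\ell(g)/p}.
\]
\end{lemma}

\begin{proof}
Write $f=\phi*f_0*\psi$. Then $f(g)=\int f_0\Theta_g$, where $\Theta_g(w)=\int\phi(x)\psi(w^{-1}x^{-1}g)\,dx$. We have $\|\Theta_g\|_1\le C$, and $\|\Theta_g\|_\infty\le Ce^{-\ell(g)}$ by the volume estimate in \ref{G1}. H\"older's inequality gives the first bound. The second follows in the same way, because $\phi(u\,\cdot)-\phi$ and $\psi(\cdot\,v)-\psi$ are $O(|u|)$ and $O(|v|)$ and have supports in a fixed compact set.
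\end{proof}

For a function $c$ on $\Lambda$, let $\|c\|_*$ be the norm of convolution by $c$ on $\ell^p(\Lambda)$. It is at most $\|c\|_1$, and it is unchanged when $c$ is translated or multiplied by a unitary character. For $c$ supported in $\Lambda_I$, it can be computed on $\ell^p(\Lambda_I)$.

\begin{lemma}\label{lem:const}
Let $f\in\cF_1$, $x,y\in G$ and $N=N_I$. The constant term
\[
c(a)=\delta(a)^{1/p}\int_Nf(xany)\,dn\qquad(a\in\Lambda_I)
\]
satisfies $\|c\|_*\le Ce^{C(\ell(x)+\ell(y))}$.
\end{lemma}

\begin{proof}
The integral converges absolutely by Lemma~\ref{lem:pointwise} and \ref{G2}. Write $f=\phi*f_0*\psi$, and give $\Sigma=\Lambda_IN$ the right Haar measure that equals $\delta(a)\,dn$ on $aN$.

Consider the kernels $\psi(gw^{-1}y)$ and $\phi(xwg^{-1})$, where $g\in G$ and $w\in\Sigma$. Their absolute integrals in $g$ are bounded. For fixed $g$, they are supported in a right translate of a ball in $\Sigma$ of radius $2\ell(y)+O(1)$, respectively $2\ell(x)+O(1)$. Balls have at most exponential volume, so Schur's test bounds the associated operators $L^p(\Sigma)\to L^p(G)$ and $L^p(G)\to L^p(\Sigma)$. Composing them with $\lambda(f_0)$, we find that the kernel $f(xww'^{-1}y)$ has norm at most $Ce^{C(\ell(x)+\ell(y))}$ on $L^p(\Sigma)$.

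Let $v,v'$ be finitely supported on $\Lambda_I$, and let $V$ run through a F\o lner sequence in $N$. Test the kernel on the functions
\[
an\mapsto(\delta(a)|V|)^{-1/p}v(a)\one_V(n),\qquad an\mapsto(\delta(a)|V|)^{-1/p'}v'(a)\one_V(n),
\]
whose norms are $\|v\|_p$ and $\|v'\|_{p'}$. By dominated convergence, the pairing tends to
\[
\sum_{a,a'}v'(a)v(a')\delta(a)^{1/p}\delta(a')^{1/p'}\int_Nf(xana'^{-1}y)\,dn=\sum_{a,a'}v'(a)v(a')c(aa'^{-1}).\qedhere
\]
\end{proof}

\subsection{Intertwining operators}
Let $Q=MN=Q_I$ with $I\neq\emptyset$, and let $H\colon M\to\mathfrak a_M$ be the usual logarithm map. For a tempered unitary representation $\pi$ of $M$, not necessarily irreducible, consider
\[
\cJ(\pi,\nu)\colon\mathrm{Ind}_Q^G(\pi,\nu)\to\mathrm{Ind}_{\bar Q}^G(\pi,\nu),\qquad\cJ(\pi,\nu)F(g)=\int_{\bar N}F(\bar ng)\,d\bar n .
\]
Induction is normalized, and both spaces are realized on $K$. The $K\cap M$-finite coefficients of $\pi$ are dominated by Harish-Chandra's function of $M$ \cite{CHH}. Hence, when $\mathrm{Re}\,\nu$ is strictly dominant, the integral converges weakly on $K$-finite vectors \cite[Ch.~VII]{Knapp} and respects direct integrals. On the $K$-types in a finite set $\cT$, it is holomorphic in $\nu$ and bounded locally uniformly in $\mathrm{Re}\,\nu$.

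Put $s=2/p-1$. For irreducible $\pi$, let $c_\pi$ be its Casimir eigenvalue.

\begin{lemma}\label{lem:inv}
Assume \eqref{eq:generic}. There is $\eta_0>0$, depending only on $G$ and $p$, with the following property. For each $\cT$ there are $C,d$ such that, for all irreducible tempered $\pi$ and all real $\nu$ with $|\nu-s\rho_Q|\le\eta_0$, the operator $\cJ(\pi,\nu)$ is invertible on the $K$-types in $\cT$, with inverse of norm at most $C(1+|c_\pi|)^d$.
\end{lemma}

\begin{proof}
The representation $\pi$ is a summand of one induced from $(\sigma,i\mu)$. Here $L={}^0L\,A_L$ is a Levi subgroup of $M$, $\sigma$ is a discrete series of ${}^0L$, and $\mu\in\mathfrak a_L^*$. Up to conjugacy, only finitely many $(L,\sigma)$ contribute to $\cT$. For these, $|\mu|^2\le C(1+|c_\pi|)$.

By induction in stages and the product formula \cite{Arthur,Knapp}, $\cJ(\pi,\nu)$ is a direct summand of a product of operators $\cJ_\zeta(z)$, one for each reduced root $\zeta$ of $A_L$ in $\mathfrak n$. Each is induced from the intertwining operator of a Levi subgroup $L_\zeta$ in which $L$ is maximal. It depends only on $z=\langle\nu+i\mu,\zeta\rangle$, and $\mathrm{Re}\,z>0$. We use two results about these factors.

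\begin{enumerate}[label=(\alph*)]
\item (Speh--Vogan \cite[Thm 1.1]{SV}.) Let $\xi$ be the Harish-Chandra parameter of $\sigma$, relative to a compact Cartan subalgebra $\mathfrak t$ of ${}^0L$. If the representation of $L_\zeta$ induced from $(\sigma,\nu+i\mu)$ is reducible, then $\langle\xi+\nu+i\mu,\alpha^\vee\rangle\in\Z$ for some root $\alpha$ of $\mathfrak t\oplus\mathfrak a_L$ in $L_\zeta$ that is nonzero on $\mathfrak a_L$.
\item (Arthur \cite[Thm 2.1 and \S3]{Arthur}.) On the $K$-types in $\cT$, the operator $\cJ_\zeta(z)$ is a generically invertible rational function of $z$, times a finite product of scalars $\Gamma(cz+a)/\Gamma(cz+b)$ with $c$ real and nonzero.
\end{enumerate}

In (a), $\alpha^\vee+\theta\alpha^\vee$ is a cocharacter of the compact torus, where $\theta$ is the Cartan involution. The parameter $\xi$ differs from a weight of this torus by a half sum $\rho_L$ of roots of $L$, and $\rho_L(\alpha^\vee+\theta\alpha^\vee)=2\rho_L(\alpha^\vee)\in\Z$. So $2\langle\xi,\alpha^\vee\rangle\in\Z$, and reducibility forces $2\langle\nu,\alpha^\vee\rangle\in\Z$.

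The root $\alpha$ occurs in $\mathfrak n$ or $\bar{\mathfrak n}$, so $m=|\langle2\rho_Q,\alpha^\vee\rangle|$ is a positive integer. Moreover $m\le2(\mathsf h-1)$, since $2\rho_Q$ is a sum of two Weyl conjugates of the half sum of positive roots of $\mathfrak g_{\mathbb C}$. By \eqref{eq:generic}, $sm\notin\Z$. Hence there is no reducibility for $\nu$ within some distance $\eta_0$ of $s\rho_Q$, and $\eta_0$ depends only on $G$ and $p$.

A nonzero intertwiner with irreducible source is injective. So $\det\cJ_\zeta(z)$ has no zero in the closed vertical strip where $z$ lies. By (b) and Stirling's formula, it is bounded below there by $C^{-1}(1+|z|)^{-d}$. As $\cJ_\zeta$ is bounded on the strip, Cramer's rule concludes the proof.
\end{proof}

Put $\Omega_0=KD$. The next lemma is the only place where Lemma~\ref{lem:inv} is used.

\begin{lemma}\label{lem:param}
Assume \eqref{eq:generic}. There is $\eta>0$, depending only on $G$ and $p$, with the following property. Let $\psi\in\cH$, $y\in\Omega_0$ and $\theta_0(g)=\psi(g^{-1}y)$. There is a left $N$-invariant function $\theta_1$ on $G$ such that
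\[
\int_G|\theta_1|\,e^{-\ell_Q/p+\eta\ell}\le C_\psi,\qquad\int_{\bar N}\theta_1(\bar ng)\,d\bar n=\int_{\bar N}\theta_0(\bar ng)\,d\bar n\quad\text{for almost every }g .
\]
\end{lemma}

\begin{proof}
The right $K$-types of $\theta_0$ lie in a finite set $\cT$ independent of $y$. Let $\mathsf r$ be the right regular representation of $M$. Identify $\mathrm{Ind}_Q^G(\mathsf r,\nu)$ with the space of left $N$-invariant functions $\theta$ such that
\[
(m,k)\mapsto\delta_Q(m)^{-1/2}e^{-\nu(H(m))}\theta(mk)
\]
is square integrable, and do likewise for $\bar Q$. Then $\cJ(\mathsf r,\nu)$ becomes $\theta\mapsto\int_{\bar N}\theta(\bar n\,\cdot)\,d\bar n$.

The function $v=\int_{\bar N}\theta_0(\bar n\,\cdot)\,d\bar n$ is smooth and compactly supported modulo $\bar N$. It therefore lies in the domain of every power of the Casimir operator of $M$, with bounds uniform in $y$. Decompose $\mathsf r$ by the Plancherel theorem. For $|\mathrm{Re}\,\nu-s\rho_Q|<\eta_0$, Lemma~\ref{lem:inv} gives a unique preimage $\theta^\nu$ of $v$ with $K$-types in $\cT$; the imaginary part of $\nu$ is absorbed by twisting $\pi$. The norm of $\theta^\nu$ is bounded uniformly in $\nu$ and $y$.

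Each Plancherel component of $\theta^\nu$ is holomorphic in $\nu$. By Morera and Fubini, $\nu\mapsto\theta^\nu$ is then holomorphic as a map into distributions. By uniqueness it does not depend on $\mathrm{Im}\,\nu$, so it is constant. Call its value $\theta_1$. Letting $\nu$ take finitely many values around $s\rho_Q$, and noting that $(1+s)/2=1/p$, we get $\eta_1>0$ with
\begin{equation}\label{eq:L2}
\int_K\int_M|\theta_1(mk)|^2\,\delta_Q(m)^{-2/p}e^{2\eta_1|H(m)|}\,dm\,dk\le C_\psi .
\end{equation}

It remains to deduce the weighted $L^1$ bound. Use the coordinates $g=mnk$, in which $dg=dm\,dn\,dk$. Write $m=k_1ak_2$ in the Cartan decomposition of $M$, and put $n'=k_2nk_2^{-1}$. Then
\[
\ell_Q(mn)\ge\bar\beta(an')=\ell_Q(m)+\bar\beta(n'),\qquad\ell(mn)\le\ell(m)+C(1+\bar\beta(n')).
\]
For small $\eta$, \ref{G2} shows that integration over $N$ leaves the weight
\[
Ce^{-\ell_Q(m)/p+\eta\ell(m)}\le C\,\delta_Q(m)^{-1/p}\,e^{-(1/p-C\eta)\ell_M(m)+C\eta|H(m)|}.
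\]
The set $\{\ell_M\le u,\ |H|\le u'\}$ has volume $O((1+u+u')^re^u)$, and $2/p>1$. So for small $\eta$, Cauchy--Schwarz and \eqref{eq:L2} give the bound. The bound also shows that the $\bar N$-integral of $\theta_1$ converges absolutely almost everywhere.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

Throughout, $R$ is large and $t=\log R$. We write $X\lessapprox Y$ if $X\le Ct^CY$, uniformly in all points involved. We write $O(R^{-\infty})$ for a quantity that is $O(R^{-j})$ for every $j$.

A \emph{box} is a product of intervals in $\Lambda$. The $L^1$ bound for the Dirichlet kernel gives $\|\one_Bc\|_*\lessapprox\|c\|_*$ for every box $B$ with sides $O(R)$.

\subsection{Profiles of $K$-finite kernels}

\begin{definition}
For $f\in\cF_1$ and $x,y\in G$, the \emph{profile} of $f$ is the function
\[
f_{x,y}(a)=\delta(a)^{1/p}f(xay)\qquad(a\in\Lambda).
\]
We say that $f$ has \emph{exponent} $\gamma\ge0$ if $\|\one_{[0,R]^S}f_{x,y}\|_*=O(R^\gamma)$, uniformly in $x,y\in\Omega_0$.
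\end{definition}

By Lemma~\ref{lem:pointwise}, every $f\in\cF_1$ has exponent $r$.

Partition the box $[0,R]^S$ into \emph{cells} as follows. In a cell, the coordinates in some subset $I'\subset S$ range over $[t^5,R]$, and the others take fixed values less than $t^5$. There are $O(t^{5r})$ cells.

\begin{lemma}\label{lem:cells}
Let $f\in\cF_1$ have exponent $\gamma$, and let $\ell(x),\ell(y)\le t^4$. On each cell, the function $d(a)=\ell(xay)-\log\delta(a)$ is constant up to $O(R^{-\infty})$. For every box $B\subset[0,R]^S$,
\[
\|\one_Bf_{x,y}\|_*\lessapprox R^\gamma\max_{a\in B}e^{-d(a)/p}.
\]
\end{lemma}

\begin{proof}
We may assume that $B$ lies in one cell. Write its points as $a=ba'$, where $b\in\Lambda_{S\setminus I'}$ is fixed and $a'\in\Lambda_{I'}$. Decompose $x=km_1n$ and $y=\bar nm_2l$ relative to $Q_{I'}$. Then
\[
xay=u\,(km_1am_2l)\,v,\qquad u=(km_1)\,a\bar na^{-1}(km_1)^{-1},\quad v=y^{-1}a^{-1}na\,y .
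\]
By \ref{G1} and \ref{G3}, $|u|,|v|\le e^{Ct^4-t^5}=O(R^{-\infty})$.

Write $m_1bm_2=k'zl'$ in the Cartan decomposition of $M_{I'}$. The Cartan projection is Lipschitz, so $z$ is within $O(t^4)$ of $b$. Its coordinates outside $I'$ are nonnegative. Hence $za'\in A^+$ throughout the cell, and
\[
xay=u\,(kk'\,za'\,l'l)\,v .
\]
It follows that $d(a)=d_0+O(R^{-\infty})$, with $d_0=\log\delta(zb^{-1})$.

Write $z=\omega b'$ with $\omega\in D$ and $b'\in\Lambda$. Then $b'a'\in[0,2R]^S$, and Lemma~\ref{lem:pointwise} gives
\[
f_{x,y}(a)=e^{-d_0/p}\Bigl(\delta(\omega)^{1/p}f_{kk'\omega,\,l'l}(b'a')+O(R^{-\infty})\Bigr).
\]
The error is estimated in $\ell^1$. The main term is a translate of a profile with parameters in $\Omega_0$, restricted to a box.
\end{proof}

\subsection{Lowering the exponent}
We assume \eqref{eq:generic} in this subsection. The next lemma recovers the profile far out along a face from the constant term.

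\begin{lemma}\label{lem:face}
There are constants $\kappa,C_1\ge1$, depending only on $G$ and $p$, with the following property. Suppose that $j\ge1$ and that every element of $\cF_j$ has exponent $\gamma$. Let $f\in\cF_{j+1}$, $1\le L\le t$, $\ell(x)\le L$ and $y\in\Omega_0$. Let $I\ne\emptyset$, and let $B\subset\Lambda_I\cap[0,R]^S$ be a box whose $I$-coordinates are at least $\kappa^2L$. Then
\[
\|\one_Bf_{x,y}\|_*\lessapprox e^{C_1L}+R^\gamma e^{-2L}.
\]
\end{lemma}

\begin{proof}
Write $f=f'*\psi$ and $f'=\phi*f''$, with $\phi,\psi\in\cH$ and $f',f''\in\cF_j$. Let $Q=MN=Q_I$, and take $\theta_0,\theta_1$ from Lemma~\ref{lem:param}. Then
\begin{equation}\label{eq:split}
f_{x,y}=\int_Gf'_{x,g}\,\theta_0(g)\,dg=\int_Gf'_{x,g}\,\theta_1(g)\,dg+\int_Gf'_{x,g}\,(\theta_0-\theta_1)(g)\,dg .
\end{equation}
By \eqref{eq:lQ}, $\ell(xag)-\log\delta(a)\ge\ell_Q(g)-L$ for $a\in B$. So Lemma~\ref{lem:cells} gives
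\begin{equation}\label{eq:GP}
\|\one_Bf'_{x,g}\|_*\lessapprox R^\gamma e^{L}e^{-\ell_Q(g)/p}\qquad\text{if }\ell(g)\le t^4 .
\end{equation}
By Lemma~\ref{lem:pointwise}, the same bound holds for all $g$ with $R^r$ in place of $R^\gamma$. The measure $(|\theta_0|+|\theta_1|)e^{-\ell_Q/p}dg$ gives mass $O(e^{-\eta u})$ to $\{\ell>u\}$. Thus the region $\ell(g)>t^3$ contributes $O(R^{-\infty})$ to each integral below, and we may use \eqref{eq:GP} throughout.

\emph{The first integral on the right of \eqref{eq:split}.} Use the coordinates $g=mnk$, in which $\theta_1(g)=\theta_1(mk)$. Where $\ell(m)>\kappa L$, \ref{G1} gives $\ell(g)\ge c\kappa L-1$. This part contributes $\lessapprox R^\gamma e^{L-c\eta\kappa L}$. Since $\Lambda_I$ centralizes $M$, the remaining part equals
\[
\int_K\int_{\ell(m)\le\kappa L}\theta_1(mk)\Bigl(\delta(a)^{1/p}\int_Nf'(xm\,an\,k)\,dn\Bigr)dm\,dk .
\]
By Lemma~\ref{lem:const} and \eqref{eq:L2}, its contribution is $\lessapprox e^{C\kappa L}$.

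\emph{The second integral.} Use the coordinates $g=\bar nmk$. The $\bar N$-integrals of $\theta_0-\theta_1$ vanish, so we may replace $f'_{x,g}$ by $f'_{x,g}-f'_{x,mk}$. As $\ell_Q(mk)=\ell_Q(g)$, both terms obey \eqref{eq:GP}. Hence the region $\ell(g)>\kappa L$ contributes $\lessapprox R^\gamma e^{L-\eta\kappa L}$.

Suppose now that $\ell(g)\le\kappa L$. Then $xag=u(a)\,xamk$, where $u(a)=xa\bar na^{-1}x^{-1}$. By \ref{G3}, we have $|u(a)|\le Ce^{C\kappa L-\kappa^2L}$ on $B$. On a given cell, each matrix entry of $a\bar na^{-1}$ is either constant or $O(R^{-\infty})$. So on the intersection of $B$ with a cell, $u(a)$ equals one of its values $u_0$ up to $O(R^{-\infty})$. Lemma~\ref{lem:pointwise} lets us replace $u(a)$ by $u_0$, at the cost of a negligible error in $\ell^1$. Furthermore,
\[
f'(u_0w)-f'(w)=\int_G\bigl(\phi(u_0v)-\phi(v)\bigr)f''(v^{-1}w)\,dv ,
\]
where $\phi(u_0\,\cdot)-\phi$ is $O(|u_0|)$ and is supported in a fixed compact set. Apply \eqref{eq:GP} to $f''$, with $v^{-1}x$ in place of $x$, and sum over the cells. This region contributes $\lessapprox R^\gamma e^{L+C\kappa L-\kappa^2L}$.

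For $\kappa$ large, the three terms containing $R^\gamma$ are $\lessapprox R^\gamma e^{-2L}$.
\end{proof}

\begin{proposition}\label{prop:half}
There is $j\geq1$, depending only on $G$ and $p$, such that every $f\in\cF_j$ has exponent $1/2$.
\end{proposition}

\begin{proof}
Suppose that every element of $\cF_j$ has exponent $\gamma$. Let $f\in\cF_{j+1}$ and $x,y\in\Omega_0$. Fix $C_0\ge1$ with $\ell(b)\le\frac12C_0\max_\alpha\alpha(\log b)$ on $A^+$. For a small $\varepsilon>0$, put
\[
\tau_i=\varepsilon(C_0\kappa^2)^i\,t\qquad(0\le i\le r+1).
\]
Cut $[0,R]^S$ into boundedly many boxes by cutting each coordinate at the $\tau_i$. There are $r$ coordinates and $r+1$ intervals $[\tau_i,\tau_{i+1})$. So for each box there is an $i\le r$ such that no coordinate lies in $[\tau_i,\tau_{i+1})$. Let $I$ be the set of coordinates that are at least $\tau_{i+1}$.

Fixing the other coordinates splits the box into $O(t^r)$ sets $bB$, with $B\subset\Lambda_I$. If $I=\emptyset$, these are points, each contributing $O(1)$. Otherwise put $L=C_0\tau_i$. Then $\ell(xb)\le L$, $\delta(b)\le e^L$, and the $I$-coordinates in $B$ are at least $\kappa^2L$. Lemma~\ref{lem:face} gives
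\[
\|\one_{bB}f_{x,y}\|_*=\delta(b)^{1/p}\|\one_Bf_{xb,y}\|_*\lessapprox e^{(C_1+1)L}+R^\gamma e^{-L}.
\]
Choose $\varepsilon$ so that $(C_1+1)C_0\tau_r\le t/3$. Since $L\ge\varepsilon t$, the right side is at most $R^{1/3}+R^{\gamma-\varepsilon}$. Thus $f$ has exponent $\max(1/2,\gamma-\varepsilon/2)$. As $\varepsilon$ depends only on $G$ and $p$, finitely many steps starting from $\gamma=r$ finish the proof.
\end{proof}

\subsection{Conclusion of proof}
Fix a real positive definite $\chi\in C_c^\infty(-1,1)$ with $\chi(0)=1$. Then $\chi(u)=\int e^{i\xi u}\,d\mu(\xi)$ for a probability measure $\mu$ with finite first moment.

\begin{proposition}\label{prop:cut}
Let $f\in\cF_1$ have exponent $\gamma<1$, and put $f_R=\chi(\ell/R)f\in C_c(G)$. Then
\[
\limsup_{R\to\infty}\|\lambda(f_R)\|_{p\to p}\le\|\lambda(f)\|_{p\to p}.
\]
\end{proposition}

\begin{proof}
Conjugate $\lambda(f)$ by the multiplication operator $e^{i\xi\beta/R}$ and average over $\mu$. This gives an operator $W_R$ of norm at most $\|\lambda(f)\|_{p\to p}$, with kernel
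\[
f(gg'^{-1})\,\chi\bigl((\beta(g)-\beta(g'))/R\bigr).
\]
We show that $\|\lambda(f_R)-W_R\|_{p\to p}\to0$.

\emph{Transference.} Write $g=kw$ and $g'=lw'$, with $k,l\in K$ and $w,w'\in AN_0$. Write $ww'^{-1}=zn$, with $z\in A$ and $n\in N_0$. The kernel of $\lambda(f_R)-W_R$ is then $\delta(z)^{-1/p}E_{k,l}(z,n)$, where
\[
E_{k,l}(z,n)=\delta(z)^{1/p}f(kznl^{-1})\Bigl[\chi\Bigl(\frac{\log\delta(z)+d}{R}\Bigr)-\chi\Bigl(\frac{\log\delta(z)}{R}\Bigr)\Bigr],\qquad d=\ell(zn)-\log\delta(z).
\]
Haar measure on $G$ is the product of $dk$ and right Haar measure on $AN_0$. On $L^p(AN_0)$, left translation by $zn$ multiplied by $\delta(z)^{-1/p}$ defines an isometric representation. Its restriction to $\Lambda$ is a multiple of the regular representation. Writing $z=\omega a$ with $\omega\in D$ and $a\in\Lambda$, Minkowski's inequality yields
\begin{equation}\label{eq:transf}
\|\lambda(f_R)-W_R\|_{p\to p}\le C\sup_{k,l,\omega}\int_{N_0}\bigl\|a\mapsto E_{k,l}(\omega a,n)\bigr\|_*\,dn .
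\end{equation}

\emph{The negligible region.} By \ref{G2}, $d\ge\bar\beta(n)\ge0$. So $E_{k,l}$ vanishes unless $\log\delta(z)\le R$. Let $a_-$ be the largest negative part of a coordinate of $a$. Applying a simple reflection, we get $\ell(z)-\log\delta(z)\ge c\,a_--C$. Also, $\ell(z)-\log\delta(z)\le d+\ell(n)$ and $\ell(n)\le C(1+d)$. Hence $a_-+\ell(n)\le C(1+d)$.

Fix $\sigma\in(1/2,1/p)$. By Lemma~\ref{lem:pointwise},
\[
|E_{k,l}(\omega a,n)|\le Ce^{-d/p}\le Ce^{-\sigma\bar\beta(n)}e^{-c(a_-+\ell(n))}.
\]
There are $O((R+i)^r)$ points $a$ with $\log\delta(\omega a)\le R$ and $a_-=i$. So the kernel is absolutely integrable. By \ref{G2}, the region where $\ell(n)>t^2$ or $a_->t^3$ contributes $O(R^{-\infty})$ to \eqref{eq:transf}.

\emph{The main region.} Here $\ell(n)\le t^2$ and $a\in b_0[0,CR]^S$, where all coordinates of $b_0$ equal $-\lfloor t^3\rfloor$. Apply Lemma~\ref{lem:cells} with $x=k\omega b_0$ and $y=nl^{-1}$. On each translated cell, $d=d_0+O(R^{-\infty})$ for a constant $d_0$ with $\bar\beta(n)-1\le d_0\le t^4$. On that cell, the function $a\mapsto\delta(\omega a)^{1/p}f(k\omega anl^{-1})$ has norm $\lessapprox R^\gamma e^{-\bar\beta(n)/p}$. Up to $O(R^{-\infty})$, the bracket in $E_{k,l}$ equals
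\[
\int\bigl(e^{i\xi d_0/R}-1\bigr)\,\delta(\omega a)^{i\xi/R}\,d\mu(\xi).
\]
This is a superposition of unitary characters of $\Lambda$ with total mass $O(t^4/R)$. Summing over the cells and integrating in $n$, we find that \eqref{eq:transf} is $\lessapprox R^{\gamma-1}$, which tends to $0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $T$ be in the unit ball of $CV_p(G)$, and let $j$ be as in Proposition~\ref{prop:half}. The algebra $\cH$ contains an approximate identity of probability densities. To get one, convolve a smooth approximate identity on both sides with nonnegative $K$-finite approximate identities of $K$.

For $\phi$ in this approximate identity, put $f=\phi^{*j}*(T\phi)*\phi^{*j}\in\cF_j$. By \eqref{eq:smooth}, $\lambda(f)=\lambda(\phi)^jT\lambda(\phi)^{j+1}$. This operator has norm at most $1$ and tends strongly to $T$. So it suffices to show that $\lambda(f)\in\cB_p$.

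By Propositions~\ref{prop:half} and~\ref{prop:cut}, $\limsup_R\|\lambda(f_R)\|_{p\to p}\le1$. For $v\in C_c(G)$, we have $\|(f_R-f)*v\|_p\le\|f_R-f\|_p\|v\|_1\to0$. Hence $\lambda(f_R)\to\lambda(f)$ strongly, and $\lambda(f)\in\cB_p$.
\end{proof}

\section{Openness for a single convolutor: a counterexample}

The theorem of \cite{Liang} lowers the integrability exponent of an irreducible representation. We end by checking that the exponent of a single convolutor cannot be lowered in this way. This is why Lemma~\ref{lem:open} needs a pigeonhole argument. Examples of this kind on semisimple groups go back to Lohou\'e \cite{Lohoue}.

\begin{proposition}\label{prop:counter}
Let $G$ be a noncompact KS group and $1<p<2$. There is $f\ge0$ such that $\lambda(f)\in PM_p(G)$, but $\lambda(f)$ is unbounded on $L^q(G)$ for every $1\le q<p$.
\end{proposition}

\begin{proof}
Fix a compact identity neighborhood $\Omega$ and a probability density $\phi\in C_c(G)$ supported in $\Omega$. Fix exponents $q_j\ge1$ increasing strictly to $p$. Let $E_j$ be a finite disjoint union of left translates of $\Omega$, with $|E_j|\geq 1$, and put
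\[
f_j=2^{-j}C_{q_{j+1},p}^{-1}\,|E_j|^{-1/q_{j+1}}\one_{E_j},\qquad f=\sum_jf_j .
\]
By Lemma~\ref{lem:KS}, the series $\sum_j\lambda(f_j)$ converges in norm in $PM_p(G)$.

The function $\one_{E_j}*\phi$ has integral $|E_j|$ and is supported in $E_j\Omega$, which has measure $O(|E_j|)$. So $\|\one_{E_j}*\phi\|_q\ge c|E_j|^{1/q}$. Taking $E_j$ large enough, we get $\|f_j*\phi\|_q\ge j$ for all $q\le q_j$. Hence $f*\phi\notin L^q(G)$ for every $q<p$.
\end{proof}

\end{document}
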